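\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\cf}{\operatorname{cf}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\rest}{{\restriction}}
\newcommand{\ekt}{\mathfrak e(\kappa,\theta)}
\newcommand{\dkt}{\mathfrak d(\kappa,\theta)}
\newcommand{\ckt}{{\rm c}(\kappa,\theta)}
\newcommand{\bB}{\mathbb B}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bS}{\mathbb S}
\newcommand{\bv}[1]{[\![#1]\!]}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conclusion}[theorem]{Conclusion}

\title{On Eventually Different Functions with Small Range}
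\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03E05, 03E17; Secondary 03E04, 03E35}

\begin{document}

\begin{abstract}
We prove in ZFC that for $\kappa\ge\aleph_2$ the eventually different number of ${}^\kappa\omega$ determines $2^\kappa$ up to a covering number. It equals $2^\kappa$, and so does the cofinality of ${}^\kappa\omega$, if it is below $\aleph_\omega$ or if there is no inner model with a measurable cardinal. The threshold $\aleph_2$ is exact, by a model in which the reaping number of $\aleph_1$ is $\aleph_2$ and $2^{\aleph_1}$ is arbitrarily large.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

In his paper on Ciesielski's problems, Shelah \cite{Sh} studies the eventually different number $\mathfrak e_\kappa$ and the number $\ckt$ of slaloms of width $<\theta$ needed to cover ${}^\kappa\kappa$. He proves $\ckt=2^\kappa$ for strong limit singular $\kappa$ of uncountable cofinality $\theta$ \cite[1.4]{Sh}. On the other hand, by \cite[1.8]{Sh}, Cohen reals can push $2^\kappa$ above $\ckt$ for any uncountable regular $\theta$.

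That device fails for $\theta=\aleph_0$, and there one meets an old question. The number ${\rm c}(\kappa,\aleph_0)$ is the cofinality of ${}^\kappa\omega$, or the number of compact sets needed to cover $\mathbb R^\kappa$. Must it be $2^\kappa$ for uncountable $\kappa$? Jech and Prikry \cite{JP} asked this for $\aleph_1$; for larger cardinals see Comfort \cite{Co}, Monk \cite{Mo} and Brendle \cite[\S4]{Br}. Equality is known under restrictions on cardinal arithmetic, such as $\kappa^{\aleph_0}=\kappa$ (see \cite{JP} and Hathaway \cite{Ha}), and for uncountable $\kappa$ below a real-valued measurable continuum (Szyma\'nski \cite{Sz}). These results do not decide, for example, whether ${}^{\omega_2}\omega$ can have cofinality $\aleph_3$ while $2^{\aleph_0}=\aleph_4$.

Our main result is that from $\aleph_2$ on no assumption on the continuum is needed. It holds even for the eventually different number $\mathfrak e(\kappa,\aleph_0)$ of ${}^\kappa\omega$, which is at most the cofinality. The first section collects the definitions. In the second we prove a ZFC theorem (\ref{main}) which gives
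\[
\mathfrak e(\kappa,\aleph_0)={\rm c}(\kappa,\aleph_0)=2^\kappa\qquad\text{for }\kappa\ge\aleph_2,
\]
provided that $\mathfrak e(\kappa,\aleph_0)<\aleph_\omega$, or that there is no inner model with a measurable cardinal. In these cases, given fewer than $2^\kappa$ functions from $\kappa$ to $\omega$, a single function agrees with each of them at $\kappa$ places. The theorem applies to every regular $\theta$ in place of $\aleph_0$, with threshold $(2^{<\theta})^{++}$. We do not know whether the proviso can be dropped.

The last two sections concern $\aleph_1$. We force (in \ref{model})
\[
\mathfrak r_{\aleph_1}=\aleph_2<\mathfrak r_{\aleph_0}=\mathfrak u_{\aleph_1}=2^{\aleph_1},
\]
with $2^{\aleph_1}$ arbitrarily large. The bare inequality $\mathfrak r_{\aleph_1}<2^{\aleph_1}$ is known to follow from adding $\aleph_\omega$ Cohen reals to a model of GCH, but there $\mathfrak r_{\aleph_1}$ is singular and the gap comes from K\"onig's theorem. Our model also shows that the threshold in the main theorem is exact.

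The counting of branches in \ref{main} is the almost disjoint functions argument of \cite{JP}. The contrast between $\aleph_1$ and $\aleph_2$ was suggested by strong chains modulo finite: Koszmider \cite{Ko} forced them over $\omega_1$, and Shelah \cite{Sh2} refuted an analogue over $\omega_2$. Our preparatory forcing adds a system of such chains. The final forcing is a variant of Grigorieff's \cite{Gr}, and its dense sets are sealed in the manner of Jensen \cite{Je}.

\begin{notation}
\begin{enumerate}
\item $(\forall^\kappa i)$ means ``for all but fewer than $\kappa$ many $i<\kappa$''.
\item $\cf([\nu]^\tau)$ is the cofinality of $[\nu]^{\le\tau}$ under inclusion.
\item Since we use Boolean algebras, stronger conditions are smaller. We often omit the dots on names.
\end{enumerate}
\end{notation}

\section{Around $\ekt$ and $\ckt$}

\begin{definition}
Let $\theta\le\kappa$ be infinite cardinals, $\theta$ regular. A \emph{slalom} is a sequence of sets of size $<\theta$.
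\begin{enumerate}
\item $\ekt$ is the least size of a family $F\subseteq{}^\kappa\theta$ such that
\[(\forall g\in{}^\kappa\theta)(\exists f\in F)(\forall^\kappa i)(g(i)\ne f(i)).\]
\item $\dkt$ is defined in the same way with $g(i)<f(i)$.
\item $\ckt$ is the least size of a family $\mathcal S$ of slaloms such that
\[(\forall g\in{}^\kappa\kappa)(\exists \bar S\in\mathcal S)(\forall^\kappa i)(g(i)\in S_i).\]
\item $\mathfrak r_\kappa$ is the least size of a family in $[\kappa]^\kappa$ such that no set splits every member into two parts of size $\kappa$. The least size of a base of a uniform ultrafilter on $\kappa$ is $\mathfrak u_\kappa$.
\end{enumerate}
\end{definition}

For regular $\kappa$, the cardinal $\mathfrak e_\kappa$ of \cite{Sh} is $\mathfrak e(\kappa,\kappa)$. The following facts are routine.

\begin{proposition}\label{basic}
\begin{enumerate}
\item The cardinals $\ekt$, $\dkt$, $\ckt$ do not change if $(\forall^\kappa i)$ is replaced by $(\forall i<\kappa)$.
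\item $\cf(\ekt)>\kappa$.
\item $\ekt\le\dkt=\ckt\le2^\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Partition $\kappa$ into sets $I_\alpha$ ($\alpha<\kappa$) of size $\kappa$.

(1) All three cardinals exceed $\kappa$, since the $\alpha$th member of a family can be defeated on $I_\alpha$. Copy a given $g$ onto every $I_\alpha$. An exceptional set of size $<\kappa$ misses some $I_\alpha$. So the restrictions of a witnessing family to the sets $I_\alpha$ witness the stronger definition.

(2) Suppose that a witness for the stronger definition is a union of sets $F_\alpha$ ($\alpha<\kappa$), each of size $<\ekt$. Choose $g\rest I_\alpha$ to agree somewhere with each member of $F_\alpha$. Then $g$ defeats the whole family.

(3) Only $\ckt\le\dkt$ needs an argument. By induction on $\kappa\ge\theta$ we find $h_\alpha:J\to\theta$ ($\alpha<\kappa$), with $|J|\le\kappa$, such that no $\theta$ of these functions have a common pointwise bound.

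For every ordinal $\beta\in[\theta,\kappa)$ take such a family indexed by $\beta$, on its own set of coordinates, and use zero functions for the indices $\alpha\ge\beta$. If $\cf(\kappa)=\theta$, fix a cofinal sequence $\langle\kappa_\varepsilon:\varepsilon<\theta\rangle$ and add one coordinate at which $h_\alpha$ has value $\min\{\varepsilon:\alpha<\kappa_\varepsilon\}$. This works, since a set of $\theta$ indices either has $\theta$ members below some $\beta<\kappa$, or is cofinal of order type $\theta$.

Now let $g\in{}^\kappa\kappa$. If $f$ dominates the function $(i,j)\mapsto h_{g(i)}(j)$ on $\kappa\times J$, then $g(i)$ belongs to $\{\alpha:h_\alpha\le f(i,\cdot)\}$, a set of size $<\theta$.
\end{proof}

\section{Computing the power of $\kappa$}

Fix a regular $\theta$ and an infinite cardinal $\sigma=\sigma^{<\theta}$. The main case is $\theta=\sigma=\aleph_0$. Give ${}^\sigma2$ the topology whose basic sets are determined by partial functions of size $<\theta$. There are $\sigma$ basic sets, they are clopen, and intersections of fewer than $\theta$ open sets are open.

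\begin{lemma}\label{cells}
If $R\subseteq{}^\sigma2$ and $|R|\ge\theta$, then there are basic sets $B^R_\varepsilon$ ($\varepsilon<\theta$) whose intersections with $R$ are nonempty and pairwise disjoint.
\end{lemma}

\begin{proof}
This is clear if $R$ is discrete. Otherwise let $z$ be a non-isolated point of $R$, and choose the sets recursively, all omitting $z$. At each stage the complement of the earlier sets is a neighbourhood of $z$. So it contains another point of $R$, together with a basic neighbourhood of that point which omits $z$.
\end{proof}

Fix such a sequence for each $R$. We regard a function into $\theta$ as telling us, at every coordinate, which cell to discard.

\begin{definition}\label{discard}
Let $\langle f_j:j<\sigma^+\rangle$ be functions from a set $I$ to $\theta$. For $a\in I$ define $R_j(a)$, $j\le\sigma^+$, as follows. Let $R_0(a)={}^\sigma2$, and take intersections at limits. If $R=R_j(a)$, put
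\[
R_{j+1}(a)=\begin{cases}R\setminus B^R_{f_j(a)}&\text{if }|R|\ge\theta,\\ R&\text{otherwise.}\end{cases}
\]
Note that $R_j$ depends only on $\langle f_l:l<j\rangle$. A family $F\subseteq{}^I\theta$ is \emph{avoiding} if every $g\in{}^I\theta$ differs everywhere from some member of $F$.
\end{definition}

\begin{lemma}\label{play}
\begin{enumerate}
\item $|R_{\sigma^+}(a)|<\theta$ for every $a\in I$.
\item If $F$ is avoiding and $r_a\in R_j(a)$ for all $a\in I$, then $f_j\in F$ can be chosen so that $r_a\in R_{j+1}(a)$ for all $a\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise a basic set is discarded at $a$ in each of $\sigma^+$ steps. No basic set is discarded twice, and there are only $\sigma$ of them.

(2) For each $a$, at most one value of $f_j(a)$ would discard $r_a$. Avoid these values.
\end{proof}

Thus $\sigma^+$ members of an avoiding family confine any sequence $\langle r_a:a\in I\rangle$ to a slalom. Counting all sequences of $\sigma^+$ members gives no bound on $2^{\sigma^+}$. The point of the next proof is that, given $\sigma^{++}$ coordinates, a suitable sequence can be recovered from a small set covering it and a bounded part of the data.

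\begin{theorem}\label{key}
Let $\kappa\ge\theta$ and $\mu=\ekt$.
\begin{enumerate}
\item $\ckt\le\mu^{\sigma^+}$.
\item If $\kappa\ge\sigma^{++}$, then $2^{\sigma^+}\le\cf([\mu]^{\sigma^+})$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \ref{basic}(1), on every set of size at most $\kappa$ there is an avoiding family of size at most $\mu$.

(1) Identify $\theta$ with a subset of ${}^\sigma2$ and let $I=\kappa$. By \ref{play}, each $g\in{}^\kappa\theta$ is confined to a slalom determined by $\sigma^+$ members of the avoiding family. As $\theta$ is regular, $\dkt\le\mu^{\sigma^+}$. Apply \ref{basic}(3).

(2) Let $I=\sigma^{++}\times\sigma^+$, and let $F\subseteq{}^I\theta$ be a well-ordered avoiding family with $|F|\le\mu$. Put $\nu=\cf([\mu]^{\sigma^+})$, and fix a cofinal family $\mathcal E\subseteq[F]^{\le\sigma^+}$ of size at most $\nu$. For $\xi<\sigma^+$ fix an injection $k_\xi:\mathcal P(\xi)\to{}^\sigma2$.

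Suppose that $E\subseteq F$, $\beta\le\sigma^{++}$, and $\bar X=\langle X_\gamma:\gamma<\beta\rangle$ is a sequence of subsets of $\sigma^+$. The \emph{$(E,\bar X)$-run} is defined recursively for $j<\sigma^+$: let $f_j$ be the first member of $E$ for which
\[
k_\xi(X_\gamma\cap\xi)\in R_{j+1}(\gamma,\xi)\quad\text{for all }\gamma<\beta\text{ and }\xi<\sigma^+.\tag{$*$}
\]
If there is no such member, the run breaks off. The sets $R_j(a)$ are defined at all $a\in I$, although $(*)$ tests only the coordinates with $\gamma<\beta$.

If $\beta<\sigma^{++}$ and the run does not break off, let
\[
W(E,\bar X)=\{X\subseteq\sigma^+:(\forall\xi<\sigma^+)\ k_\xi(X\cap\xi)\in R_{\sigma^+}(\beta,\xi)\}.
\]
Otherwise let $W(E,\bar X)=\emptyset$. Then $|W(E,\bar X)|<\theta$. Indeed, $\theta$ distinct subsets of $\sigma^+$ are already distinct below some $\xi<\sigma^+$, and \ref{play}(1) applies at $(\beta,\xi)$.

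Assume $2^{\sigma^+}>\nu$. We can then choose $\bar X=\langle X_\beta:\beta<\sigma^{++}\rangle$ recursively so that
\[
X_\beta\notin\bigcup_{E\in\mathcal E}W(E,\bar X\rest\beta).
\]
By \ref{play}(2), the $(F,\bar X)$-run $\langle f_j:j<\sigma^+\rangle$ does not break off. Take $E\in\mathcal E$ containing all the $f_j$. For each $j<\sigma^+$ and each $f\in E$ preceding $f_j$, the choice of $f$ at step $j$ would violate $(*)$ at some $\gamma=\gamma(j,f)$. There are at most $\sigma^+$ of these ordinals, so they are bounded by some $\beta<\sigma^{++}$.

By induction on $j$, the $(E,\bar X\rest\beta)$-run is also $\langle f_j:j<\sigma^+\rangle$: the function $f_j$ passes the test below $\beta$, and every earlier member of $E$ fails it. But the $(F,\bar X)$-run satisfies $(*)$ at $\gamma=\beta$ as well. Hence $X_\beta\in W(E,\bar X\rest\beta)$, a contradiction.
\end{proof}

\begin{theorem}\label{main}
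Let $\theta$ be regular, $\sigma=2^{<\theta}$ and $\kappa\ge\sigma^{++}$. If $\nu\ge\ekt$ and
\[\cf([\nu]^{\sigma^+})=\cf([\nu]^\kappa)=\nu,\]
then $2^\kappa\le\nu$.
\end{theorem}

\begin{proof}
As $\theta$ is regular, $\sigma^{<\theta}=\sigma$. By \ref{key}(2), $2^{\sigma^+}\le\nu$, so
\[\nu^{\sigma^+}=\cf([\nu]^{\sigma^+})\cdot2^{\sigma^+}=\nu.\]
By \ref{key}(1), $\ckt\le\nu$. Since also $\cf([\nu]^\kappa)=\nu$, for every $\tau\le\kappa$ there are $\nu$ slaloms such that each function from $\tau$ to $\nu$ is everywhere confined to one of them.

We show $2^\tau\le\nu$ by induction on the cardinal $\tau\le\kappa$. Suppose $\tau>\sigma^+$. By the inductive hypothesis $\bigcup_{\xi<\tau}\mathcal P(\xi)$ has size at most $\nu$. So there are $\nu$ slaloms which together confine the sequences $\langle X\cap\xi:\xi<\tau\rangle$ for all $X\subseteq\tau$. If $\cf(\tau)>\theta$, one slalom serves fewer than $\theta$ sets $X$, as in the proof of \ref{key}. If $\cf(\tau)\le\theta$, it serves at most $\theta^\theta\le\nu$ sets. In either case $2^\tau\le\nu$.
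\end{proof}

\begin{conclusion}\label{equal}
Let $\theta$ be regular, $\sigma=2^{<\theta}$ and $\kappa\ge\sigma^{++}$. Then
\[\ekt=\dkt=\ckt=2^\kappa\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $\ekt<\sigma^{+\omega}$;
\item[(b)] there is no inner model with a measurable cardinal.
\end{enumerate}
\end{conclusion}

\begin{proof}
Let $\mu=\ekt$. By \ref{basic} and \ref{main} it is enough to check $\cf([\mu]^\tau)=\mu$ for $\tau\in\{\sigma^+,\kappa\}$. In case (a), $\mu=\tau^{+n}$ with $0<n<\omega$, and this is the usual induction on $n$.

In case (b) we use the covering theorem of Dodd and Jensen \cite{DJ}: every uncountable set of ordinals is contained in a set of the same cardinality belonging to the core model $K$, which satisfies GCH. As $\cf(\mu)>\tau$, every subset of $\mu$ of size $\tau$ is bounded, and $K$ has only $\mu$ bounded subsets of $\mu$.
\end{proof}

\begin{remark}
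In particular, ZFC proves that ${}^{\omega_2}\omega$ has cofinality $\aleph_3$ if and only if $2^{\aleph_2}=\aleph_3$. For uncountable $\theta$ some assumption relating $\kappa$ to $2^{<\theta}$ is necessary, by \cite[1.8(1)]{Sh}.
\end{remark}

\section{Coherent patterns}

From now on assume $2^{\aleph_0}=\aleph_1$ and $2^{\aleph_1}=\aleph_2$, and fix $\lambda=\lambda^{\aleph_1}>\aleph_2$. Let $X=\lambda\times\omega$. We will add $\lambda$ reals by a forcing whose conditions decide $\aleph_1$ bits at once. This section constructs the conditions. Although there are $\lambda$ columns, all conditions will be named in a single ccc algebra of size $\aleph_2$.

\begin{definition}
A \emph{pattern} is a function $p:X\to\{0,1,*\}$ with infinitely many stars in every column $\{\gamma\}\times\omega$. For $p,q:X\to\{0,1,*\}$ put
\[\err(p,q)=\{y\in X:p(y)\notin\{*,q(y)\}\}.\]
Write $p\sqsubseteq q$ if this set is empty, and $p\sqsubseteq^*q$ if it is finite. For a finite partial function $\tau$, let $p[\tau]$ be $p$ overwritten by $\tau$.
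\end{definition}

\begin{definition}\label{S}
A condition in $\bS$ is a triple $s=(A^s,\bB^s,p^s)$ such that:
\begin{itemize}
\item $A^s\in[\lambda]^{\le\aleph_1}$; we put $X^s=A^s\times\omega$;
\item $\bB^s$ is a complete ccc Boolean algebra whose underlying set belongs to $[\omega_2]^{\le\aleph_1}$;
\item $p^s$ is a $\bB^s$-name for a pattern with only stars outside $X^s$, identified with the map $(y,i)\mapsto\bv{p^s(y)=i}$.
\end{itemize}
Let $E^s$ name the set of stars of $p^s$ in $X^s$. We put $t\le s$ if
\begin{enumerate}
\item[(a)] $A^s\subseteq A^t$, and $\bB^s$ is a complete subalgebra of $\bB^t$;
\item[(b)] $\bB^t$ forces $p^s\sqsubseteq^*p^t$;
\item[(c)] $\bB^t$ forces that every infinite family of pairwise disjoint finite subsets of $E^s$ which belongs to $V^{\bB^s}$ has a member contained in $E^t$.
\end{enumerate}
The extension is \emph{pure} if $a\wedge\bv{F\subseteq E^t}\ne0$ whenever $F$ is finite, $0\ne a\in\bB^s$ and $a\Vdash F\subseteq E^s$.
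\end{definition}

In (c) there are then infinitely many such members. Hence $\le$ is transitive, and finite changes of $p^t$ inside $X^t$ affect neither (b) nor (c). Purity is clearly transitive too.

\begin{lemma}\label{keep}
Let $t\le s$, and let $\pi:\bB^t\to\bB^s$ be the projection.
\begin{enumerate}
\item For every nonzero $b\in\bB^t$ there is a $\bB^s$-name $C$ for a finite subset of $X^s$ with the following property. If $F$ is finite, $0\ne a\le\pi(b)$ in $\bB^s$, and $a\Vdash F\subseteq E^s\setminus C$, then $a\wedge b\wedge\bv{F\subseteq E^t}\ne0$.
\item There is $t'\le t$, with the same set of columns and the same algebra, such that $t'$ is a pure extension of $s$ and $p^s\sqsubseteq p^{t'}$ is forced.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Work in a $\bB^s$-extension in which $\pi(b)$ holds. If no finite $C$ works, we can recursively choose infinitely many pairwise disjoint finite sets $F\subseteq E^s$ such that $b$ forces $F\not\subseteq E^t$ in the quotient. This contradicts \ref{S}(c).

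(2) Take $C$ for $b=1$, and overwrite $p^t$ by $p^s$ on the finite set $C\cup\err(p^s,p^t)$. To check purity, strengthen $a$ to decide $C$, and apply (1) to $F\setminus C$.
\end{proof}

\begin{definition}\label{chain}
Let $\delta\le\omega_1$ be a limit ordinal. A \emph{chain} is a sequence $\langle s_\xi,N_\xi:\xi<\delta\rangle$ such that, writing $\bB_\xi,p_\xi,X_\xi,E_\xi$ for the objects attached to $s_\xi\in\bS$:
\begin{enumerate}
\item[$(\alpha)$] $s_\xi$ is a pure extension of $s_\eta$ for $\eta<\xi$;
\item[$(\beta)$] the sets $N_\xi\subseteq X_\xi$ are countable, increasing and continuous;
\item[$(\gamma)$] $\err(p_\eta,p_\xi)\subseteq N_\eta$ is forced for $\eta<\xi$.
\end{enumerate}
The forcing $\bP_\delta$ consists of triples $c=(\xi,b,\tau)$, where $\xi<\delta$ is the \emph{level} of $c$, $0\ne b\in\bB_\xi$, and $\tau$ is a finite partial function from $X_\xi$ to $\{0,1,*\}$. Writing $q_c=p_\xi[\tau]$, we require $b$ to force
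\[
q_c=p_\xi\text{ outside }N_\xi,\qquad\err(p_\eta,q_c)\subseteq N_\eta\text{ for all }\eta<\xi.
\]
We put $c'=(\xi',b',\tau')\le c$ if $\xi'\ge\xi$, $b'\le b$, $\tau'\supseteq\tau$ and $b'\Vdash q_c\sqsubseteq q_{c'}$.
\end{definition}

The requirements on a condition are pointwise. If its level is at least $i$, then at a point $y\in N_i$ they involve only the $p_\eta$ with $\eta<i$. Hence:
\begin{enumerate}
\item[$(\oplus)$] at such a point they are met by the value $p_i(y)$, and also by the value $q_c(y)$ below the Boolean part of any condition $c$ of level at least $i$.
\end{enumerate}

\begin{lemma}\label{limit}
\begin{enumerate}
\item If $c=(\xi,b,\tau)\in\bP_\delta$ and $\xi\le\xi'<\delta$, then $c$ has an extension $(\xi',b',\tau')$ with $\dom(\tau')\subseteq\dom(\tau)\cup N_\xi$.
\item If $\delta<\omega_1$, then $\bP_\delta$ is ccc.
\item Suppose $\bP_\delta$ is ccc. Let $\bB_\delta$ be its completion, let $A_\delta=\bigcup_{\xi<\delta}A^{s_\xi}$, and let $p_\delta$ be the union of the generic functions $\tau$, extended by stars. After renaming the elements of $\bB_\delta$, the triple $s_\delta=(A_\delta,\bB_\delta,p_\delta)$ is a pure extension of every $s_\eta$, and $\err(p_\eta,p_\delta)\subseteq N_\eta$ is forced. Every $c\in\bP_\delta$ forces $q_c\sqsubseteq p_\delta$.
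\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $F$ be the set of stars of $\tau$ outside $N_\xi$. Then $b\Vdash F\subseteq E_\xi$. By purity there is $b'\le b$ in $\bB_{\xi'}$ forcing $F\subseteq E_{\xi'}$. We may assume that $b'$ decides $e=\err(p_\xi,p_{\xi'})\subseteq N_\xi$ and $p_\xi\rest e$. Put $\tau'=\tau\cup p_\xi\rest(e\setminus\dom(\tau))$.

Then $b'$ forces that $q_c\sqsubseteq p_{\xi'}[\tau']$ and that $p_{\xi'}[\tau']=p_{\xi'}$ outside $N_\xi$. The first fact gives the required bound on the errors for $\eta\le\xi$. The second, with $(\gamma)$, gives it for $\xi<\eta<\xi'$.

(2) Among uncountably many conditions, two have the same level $\xi$, the same $\tau\rest N_\xi$, and compatible Boolean parts. Outside $N_\xi$ both finite parts are forced to agree with $p_\xi$. The meet of the Boolean parts and the union of the finite parts give a common extension.

(3) By (1), and since Boolean parts may be freely strengthened, the generic filter induces a generic filter on each $\bB_\eta$. As $(\eta,a,\emptyset)$ is a condition for every nonzero $a\in\bB_\eta$, we obtain commuting complete embeddings of the $\bB_\eta$ into $\bB_\delta$. By CH, $|\bB_\delta|\le\aleph_1$, so we may rename its elements to make these embeddings inclusions.

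A point $y\in X_\xi$ can be put into $\dom(\tau)$ by deciding $q_c(y)$. It follows that $c\Vdash q_c\sqsubseteq p_\delta$. For $c$ in the generic filter of level at least $\eta$, we therefore have $\err(p_\eta,p_\delta)\subseteq\err(p_\eta,q_c)$, which is a finite subset of $N_\eta$.

For \ref{S}(c), take a $\bB_\eta$-name for a family as there, and a condition $(\xi,b,\tau)$ with $\xi\ge\eta$. Since $s_\xi\le s_\eta$, some $b'\le b$ forces that a particular finite $F$, disjoint from $\dom(\tau)$, belongs to the family and lies in $E_\xi$. Then $(\xi,b',\tau\cup(F\times\{*\}))$ forces $F\subseteq E_\delta$. Applied to singletons, this also shows that $p_\delta$ is a pattern. Finally, if $a\Vdash F\subseteq E_\eta$, the condition $(\eta,a,F\times\{*\})$ witnesses purity.
\end{proof}

We call $s_\delta$ the \emph{limit} of the chain. A chain of length $\omega_1$ is \emph{canonical} if $s_i$ is the limit of the preceding chain for every limit $i<\omega_1$, and $\bigcup_\xi N_\xi=\bigcup_\xi X_\xi$.

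\begin{lemma}\label{ccc}
For a canonical chain, $\bP_{\omega_1}$ is ccc.
\end{lemma}

\begin{proof}
Let $c_i=(\xi_i,b_i,\tau_i)$ be conditions, indexed by the limit ordinals $i<\omega_1$, and write $q_i=q_{c_i}$. Strengthening them, assume that $\xi_i\ge i$ and that $b_i$ decides the finite set $e_i=\err(p_i,q_i)\subseteq N_i$.

Apply \ref{keep}(1) to $s_{\xi_i}\le s_i$ and $b_i$. Since $\bP_i$ is dense in $\bB_i$, there is $r_i=(\eta_i,a_i,\upsilon_i)\in\bP_i$ below the projection of $b_i$ which decides the resulting finite set to be $C_i$. We may assume that $\dom(\upsilon_i)$ includes
\[u_i=N_i\cap(e_i\cup C_i\cup\dom(\tau_i)).\]
By Fodor's lemma there is a stationary set $T$ on which $\eta_i=\eta$, $u_i=u$ and $\upsilon_i\rest N_i=\upsilon$ are constant. Since $\bB_\eta$ is ccc, some nonzero $a\in\bB_\eta$ forces that uncountably many $a_i$, $i\in T$, belong to the generic filter. Each $a_i$ forces $p_\eta[\upsilon]=p_\eta[\upsilon_i]$, so $d_0=(\eta,a,\upsilon)$ is a condition.

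\begin{claim}
For every $d\le d_0$ and $j<\omega_1$ there are $i\in T\setminus j$ and $d'=(\xi_i,b',\rho')\le d$ such that $b'\le b_i$, $\tau_i\rest(X\setminus u)\subseteq\rho'$, and $b'$ forces $q_{d'}=q_i$ outside $u$.
\end{claim}

\noindent\emph{Proof of the claim.} Write $d=(\zeta,a',\rho)$, and assume $j>\zeta$ and $\dom(\rho)\subseteq N_j$. Let $F_i$ be the set of stars of $\upsilon_i$ outside $N_i$, so $a_i\Vdash F_i\subseteq E_\eta$.

In any $\bB_\eta$-extension in which $a$ holds, there are infinitely many $i\in T\setminus j$ with $a_i$ in the generic filter and with pairwise disjoint sets $F_i$. This is because $F_i\cap N_i=\emptyset$ and the $N_i$ exhaust $X_\eta$. By \ref{S}(c) for $s_\zeta\le s_\eta$, there are $i\in T\setminus j$ and a nonzero $a''\le a'\wedge a_i$ in $\bB_\zeta$ forcing $F_i\subseteq E_\zeta$. (This is trivial if one of these $F_i$ is empty.) By $(\gamma)$, $a''$ then forces that $\upsilon_i$ agrees with $p_\zeta$ outside $N_i$. Hence
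\[r=(\zeta,a'',\rho\cup\upsilon_i)\]
is a common extension of $d$ and $r_i$ in $\bP_i$.

Let $F$ be the set of stars of $\rho$ outside $u$. As $F\subseteq N_i\setminus u$, it misses $C_i$ and $\dom(\tau_i)$. Regarded as an element of $\bB_i$, the condition $r$ forces $\rho\subseteq p_i$. By the choice of $C_i$,
\[b'=r\wedge b_i\wedge\bv{F\subseteq E_{\xi_i}}\ne0.\]
Now $b'$ forces that $\rho$ agrees with $q_i$ outside $u$. For the stars this was just arranged, and for the other values it follows from $e_i\subseteq u$.

Put $\rho'=\rho\cup\tau_i\rest(X\setminus u)$. Then $b'$ forces that $p_{\xi_i}[\rho']$ equals $q_i$ outside $u$ and equals $p_i$ on $u$. By $(\oplus)$, $d'=(\xi_i,b',\rho')$ is a condition. Also $b'$ forces $q_d\sqsubseteq p_i\sqsubseteq q_{d'}$, so $d'\le d$. The claim is proved.
\medskip

Apply the claim $3^{|u|}+1$ times in succession, with distinct indices $i$, and let $(\zeta,b,\rho)$ be the last condition obtained. Strengthen $b$ to decide $q_i\rest u$ for all these indices. Two of them, $i$ and $i'$, receive the same value $v$. Overwrite $\rho$ by $v$. By $(\oplus)$ the result is a condition, and it extends both $c_i$ and $c_{i'}$.
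\end{proof}

\begin{proposition}\label{prep}
The intersection of $\aleph_1$ open dense subsets of $\bS$ is dense, and $\bS$ is $\aleph_3$-cc.
\end{proposition}

\begin{proof}
A canonical chain can be built recursively from any $s_0$. At a successor step choose any $t\le s_\xi$, and let $s_{\xi+1}$ be the condition $t'$ of \ref{keep}(2). Clause $(\gamma)$ persists since $p_\xi\sqsubseteq p_{\xi+1}$. The set $N_{\xi+1}$ may include any prescribed countable subset of $X^t$, so bookkeeping ensures $\bigcup N_\xi=\bigcup X_\xi$. At limit steps use \ref{limit}. By \ref{ccc} the chain has a limit in $\bS$, which proves the first assertion.

We have $\aleph_2^{\aleph_1}=\aleph_2$. So among $\aleph_3$ conditions there are two, $s$ and $t$, with the same algebra and the same names on $X^s\cap X^t$, by the $\Delta$-system lemma. Using $p^s$ on $X^s$ and $p^t$ on $X^t$ gives a common extension.
\end{proof}

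\section{Unsplit families on $\omega_1$}

Let $G\subseteq\bS$ be generic over $V$. By \ref{prep}, $V[G]$ has no new $\omega_1$-sequences, and any $\aleph_1$ members of $G$ have a lower bound in $G$. Hence $\bB=\bigcup_{s\in G}\bB^s$ is a complete ccc algebra of size at most $\aleph_2$, with each $\bB^s$ as a complete subalgebra. Every $\gamma<\lambda$ belongs to $A^s$ for some $s\in G$, since a column of stars can always be added.

Let $V_1$ be a $\bB$-generic extension of $V[G]$. It has the same cardinals as $V$, and satisfies $2^{\aleph_1}=\aleph_2$ and $\lambda^{\aleph_1}=\lambda$. The patterns $p^s$, $s\in G$, form a $\sqsubseteq^*$-directed family in $V_1$.

\begin{definition}
In $V_1$, let $\bQ$ consist of the patterns $g$ such that $g\sqsubseteq^*p^s$ for some $s\in G$. A condition $g'$ extends $g$ if $g\sqsubseteq g'$.
\end{definition}

The set $\bQ$ is closed under finite changes. By directedness, two conditions are compatible unless one has $0$ where the other has $1$. So $\bQ$ adds a function $x:X\to2$, the generic filter is $\{g\in\bQ:g\sqsubseteq x\}$, and $p^s\sqsubseteq^*x$ for all $s\in G$.

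\begin{lemma}\label{seal}
In $V_1$, let $D_\zeta$ ($\zeta<\omega_1$) be open dense subsets of $\bQ$. There is $s\in G$ such that for every $\zeta$ and every finite $u_0\subseteq X^s$ there is a finite $u$, $u_0\subseteq u\subseteq X^s$, with
\[p^s[w]\in D_\zeta\quad\text{for all }w\in{}^u2.\]
\end{lemma}

\begin{proof}
We start with two observations. First, given $\zeta$ and a finite $u$, every condition of $\bQ$ extends to some $g$ with $g[w]\in D_\zeta$ for all $w\in{}^u2$. To see this, treat the finitely many $w$ in turn, each time restoring the original values on $u$.

Second, consider in $V[G]$ a $\bB$-name $g$ for a member of $\bQ$. By the ccc and directedness, there is $t\in G$ such that $g$ is forced to have only stars outside $X^t$ and to satisfy $g\sqsubseteq^*p^t$. The name then involves at most $\aleph_1$ Boolean values. Strengthening $t$, we may take it to be a $\bB^t$-name in $V$.

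Now work in $V$, with names forced to denote open dense sets $D_\zeta$. By the two observations, below any $s_0$ we can build a canonical chain as in \ref{prep} with the following property. For every $\xi$, every $\zeta\le\xi$ and every finite $u\subseteq N_\xi$, there is a $\bB_{\xi+1}$-name $g=g_{\xi,\zeta,u}$ such that
\begin{enumerate}
\item[(i)] $\bB_{\xi+1}$ forces that $p_\xi\sqsubseteq g$ and that $\err(g,p_{\xi+1})$ is a finite subset of $N_{\xi+1}$;
\item[(ii)] $(s_{\xi+1},1)$ forces in $\bS*\bB$ that $g[w]\in D_\zeta$ for all $w\in{}^u2$.
\end{enumerate}
There are countably many demands at each step, and the possible errors in (i) form a countable set by the ccc, so $N_{\xi+1}$ can be chosen to include them.

We show that the limit $s_{\omega_1}$ forces the conclusion. Fix $\zeta$ and a finite $u_0\subseteq X_{\omega_1}$. By \ref{limit}(1), any condition of $\bP_{\omega_1}$ extends to some $c=(\xi,b,\tau)$ with $\zeta\le\xi$ and $u_0\subseteq u=\dom(\tau)\subseteq N_\xi$. Let $g=g_{\xi,\zeta,u}$. Choose $b'\le b$ in $\bB_{\xi+1}$ deciding $e=\err(g,p_{\xi+1})\setminus u$ and $g\rest e$, and put
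\[c'=(\xi+1,\ b',\ \tau\cup g\rest e).\]
Outside $u$, the element $b'$ forces $p_\xi\sqsubseteq g\sqsubseteq q_{c'}$. Hence it forces $q_c\sqsubseteq q_{c'}$, so no new errors occur for any $p_\eta$ with $\eta\le\xi$. As $u\cup e\subseteq N_{\xi+1}$, the triple $c'$ is a condition extending $c$. It forces $g[w]\sqsubseteq p_{\omega_1}[w]$ for all $w\in{}^u2$. Now use (ii) and the openness of $D_\zeta$.
\end{proof}

\begin{proposition}\label{read}
\begin{enumerate}
\item $\bQ$ is $\aleph_2$-cc.
\item For every $f:\omega_1^{V_1}\to{\rm Ord}$ in $V_1[x]$ there is a sequence $\langle u_\zeta,h_\zeta:\zeta<\omega_1\rangle\in V_1$ such that $u_\zeta\subseteq X$ is finite, $h_\zeta:{}^{u_\zeta}2\to{\rm Ord}$, and $f(\zeta)=h_\zeta(x\rest u_\zeta)$. In particular, $\bQ$ preserves cardinals.
\item For every such $f$ there is an uncountable $Z\in V_1$ with $f\rest Z\in V_1$.
\end{enumerate}
\end{proposition}

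\begin{proof}
(1) Let $D$ be the open dense set generated by a maximal antichain, and take $s$ from \ref{seal}. Any $g\in\bQ$ conflicts with $p^s$ on a finite set $u_0\subseteq X^s$. Taking $u\supseteq u_0$ as in \ref{seal} and a suitable $w\in{}^u2$, we find that $g$ is compatible with $p^s[w]\in D$. There are only $\aleph_1$ conditions of this form, and each lies below just one member of the antichain.

(2) Let $D_\zeta$ consist of the conditions deciding the value at $\zeta$ of a name for $f$, and take $s$ from \ref{seal}. The set $u_0=\err(p^s,x)$ is finite. In $V_1$ choose $u_\zeta\supseteq u_0$ as in \ref{seal}, and let $h_\zeta(w)$ be the value decided by $p^s[w]$. Since $p^s[x\rest u_\zeta]\sqsubseteq x$, these are as required. Each $h_\zeta$ has finite range, so $\omega_1$ is preserved. Larger cardinals are preserved by (1).

(3) In $V_1$, thin out the sets $u_\zeta$ to an uncountable $\Delta$-system with root $u$ and petals $v_\zeta$. We claim that for some $t\in G$, uncountably many petals contain no star of $p^t$.

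For some $s\in G$, the sequence of petals has a $\bB^s$-name in $V$ and is forced to consist of disjoint subsets of $X^s$. Given any $s'\le s$, add over $V^{\bB^{s'}}$ a function $X^{s'}\to\{0,1,*\}$ with finite conditions, and use it to fill in the stars of $p^{s'}$ in $X^{s'}$. By genericity, \ref{S}(c) holds and uncountably many petals are left without stars. This defines $t\le s'$, and the claim follows by density.

Let $Z\in V_1$ index those petals. On $\bigcup_{\zeta\in Z}u_\zeta$ the functions $x$ and $p^t$ differ at only finitely many points. So the restriction of $x$ to this set is in $V_1$, and hence so is $f\rest Z$.
\end{proof}

\begin{conclusion}\label{model}
Assume $2^{\aleph_0}=\aleph_1$, $2^{\aleph_1}=\aleph_2$ and $\lambda=\lambda^{\aleph_1}>\aleph_2$. In a cardinal-preserving extension:
\begin{enumerate}
\item $2^{\aleph_0}=2^{\aleph_1}=\mathfrak r_{\aleph_0}=\mathfrak u_{\aleph_1}=\lambda$;
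\item there are $\aleph_2$ uncountable subsets of $\omega_1$ such that every uncountable subset of $\omega_1$ contains one of them; in particular $\mathfrak r_{\aleph_1}=\aleph_2$;
\item $\mathfrak e(\aleph_1,\aleph_0)={\rm c}(\aleph_1,\aleph_0)=\aleph_2$, so $\sigma^{++}$ cannot be replaced by $\sigma^+$ in \ref{main}.
\end{enumerate}
\end{conclusion}

\begin{proof}
The extension is $V_1[x]$. Recall that $2^{\aleph_1}=\aleph_2$ in $V_1$. For (2), apply \ref{read}(3) to the enumeration of an uncountable set; the inequality $\mathfrak r_{\aleph_1}>\aleph_1$ is the usual diagonalization. Clause (3) follows from \ref{read}(2) and \ref{basic}.

By \ref{read}(2), $2^{\aleph_1}\le(\lambda^{\aleph_1})^{V_1}=\lambda$. For any $A\subseteq\lambda$ in $V_1$, the forcing $\bQ$ is the product of its restrictions to the columns in $A$ and to the remaining columns. By \ref{read}(1), any family of fewer than $\lambda$ infinite subsets of $\omega$ lies in $V_1[x\rest(A\times\omega)]$ for some such $A$ of size $<\lambda$. Take $\gamma\notin A$. Every condition has infinitely many stars in the column $\gamma$, so by density the set
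\[\Bigl\{n<\omega:\sum_{k<n}x(\gamma,k)\text{ is even}\Bigr\}\]
splits every member of the family. Thus $\mathfrak r_{\aleph_0}=2^{\aleph_0}=\lambda$.

Finally, a uniform ultrafilter on $\omega_1$ is countably incomplete, so it projects to a nonprincipal ultrafilter on $\omega$. The images of the sets in a base form an unsplit family. Hence $\mathfrak u_{\aleph_1}\ge\mathfrak r_{\aleph_0}=\lambda$.
\end{proof}

\begin{remark}
By \ref{model}(2), every uniform ultrafilter on $\omega_1$ in this model has a $\pi$-base of size $\aleph_2$, while by \ref{model}(1) none has a base of size less than $2^{\aleph_1}$. So Kunen's question, whether $\mathfrak u_{\aleph_1}<2^{\aleph_1}$ is consistent, is not answered here.
\end{remark}

\end{document}
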